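\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em,itemsep=3pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Acal}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title[Marked Length Spectrum Rigidity in Dimension Three]{Negatively Curved Three-Manifolds with Pinching $1/3$ Are Marked Length Spectrum Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

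\begin{document}
\begin{abstract}
We prove that a metric on a closed three-manifold with sectional curvatures in $[-3,-1]$ is determined by its marked length spectrum among all metrics with Anosov geodesic flow. The two metrics need not be close, and neither is assumed to be locally symmetric. The proof compares a Riccati inequality along geodesics with a Gauss--Bonnet inequality for wave fronts, whose key term is controlled by the geometry of bodies of constant width. We deduce marked boundary rigidity for convex domains in these manifolds, including domains with no strictly convex foliation.
\end{abstract}
\maketitle

\section{Introduction}

A smooth metric $g$ on a closed connected manifold is called \textit{Anosov} if its geodesic flow is Anosov. Negatively curved metrics are the main examples. Each nontrivial free homotopy class then contains exactly one closed geodesic. The function that assigns to each class the length of this geodesic is the \textit{marked length spectrum} of $g$.

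Burns and Katok \cite{BK} conjectured that the marked length spectrum determines a negatively curved metric up to isometry. This is the counterpart, for closed manifolds, of Michel's boundary rigidity conjecture \cite{Michel}. For surfaces it was proved by Otal \cite{Otal} and Croke \cite{Croke}, and extended to Anosov metrics by Guillarmou, Lefeuvre and Paternain \cite{GLP}. In higher dimensions it holds within a conformal class \cite{Katok} and along deformations \cite{CS}. It also holds when one metric is locally symmetric, by work of Hamenst\"adt \cite{Ham} and Besson, Courtois and Gallot \cite{BCG}. Guillarmou and Lefeuvre \cite{GL} proved it for metrics that are sufficiently close in a high $C^k$ norm.

For manifolds with boundary, Stefanov, Uhlmann and Vasy \cite{SUV} obtained global rigidity in dimension at least three by stripping off the leaves of a strictly convex foliation. Lam \cite{Lam} and Amar \cite{Amar} recently showed that even a simple manifold may lack such a foliation, and they report independent examples by Jia and by Korshunov and Petrunin. Lam's obstruction is a closed minimal surface. Closed geodesics are an obstruction as well \cite[Lemma~2.1]{PSUZ}.

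One therefore wants a global rigidity argument that uses no foliation, no symmetry and no closeness of the two metrics. We give one in dimension three.

The sections are arranged as follows. Section~\ref{sec:prelim} collects facts about Jacobi fields and Anosov flows. Section~\ref{sec:conj} shows that the two geodesic flows are $C^1$ conjugate. The conjugacy sends the unit tangent spheres of one metric to wave fronts of the other, and Section~\ref{sec:front} bounds an integral over each front from above. Section~\ref{sec:riccati} proves an opposing bound on average. Section~\ref{sec:rigidity} extracts the isometry from the case of equality.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected three-manifold, and let $g$ be a smooth metric on $M$ whose sectional curvatures satisfy
\[
 -3a^2\le K\le-a^2
\]
for some $a>0$. Let $\hat g$ be any smooth Anosov metric on $M$, for instance any negatively curved metric. If $g$ and $\hat g$ have the same marked length spectrum, then $\hat g=F^*g$ for a diffeomorphism $F$ homotopic to the identity.
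\end{theorem}

The \textit{marked boundary distance} of a manifold with boundary records the least length in each homotopy class of paths with fixed endpoints on the boundary.

\begin{corollary}\label{cor:boundary}
Let $(M,g)$ be as in Theorem~\ref{thm:main}, and let $M_0\subset M$ be a compact connected domain with nonempty smooth strictly convex boundary. Let $\hat g$ be a negatively curved metric on $M_0$ with strictly convex boundary and the same marked boundary distance as $g$. Then $\hat g$ and $g|_{M_0}$ are isometric by a diffeomorphism that fixes $\partial M_0$ pointwise.
\end{corollary}

Unless it is simply connected, such a domain contains a closed geodesic and so has no strictly convex foliation.

Theorem~\ref{thm:main} does not settle the whole Burns--Katok conjecture. The argument of Section~\ref{sec:front} is three-dimensional, and the pinching is used in Lemma~\ref{lem:algebra} and, through the inequality $\sqrt3<2$, in Section~\ref{sec:conj}.

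The closest earlier argument is Croke's proof for surfaces \cite{Croke}, which compares the Jacobi fields of conjugate flows and applies the Gauss--Bonnet theorem. The main new step here is Proposition~\ref{prop:area}: the midpoints of the diameters of a horospherically convex body of constant width sweep out nonpositive signed area. In Euclidean space the corresponding statement is the classical Wirtinger--Minkowski inequality; see \cite{MM}. In variable curvature we obtain it by counting intersections with geodesics. The last step of Section~\ref{sec:conj} is the matching argument of Gogolev and Rodriguez Hertz \cite{GRH}, which extends a theorem of Feldman and Ornstein \cite{FO}. The idea of recovering Lyapunov exponents from lengths appears, for billiards, in \cite{BDKL}.

\section{Preliminaries and auxiliary estimates}\label{sec:prelim}

Rescale both metrics so that $a=1$. Let $X$ be the universal cover of $M$. We write $\pi:SM\to M$ for the unit tangent bundle, $\varphi_t$ for the geodesic flow and $\alpha$ for the contact form, and we use the same symbols on $X$. Objects belonging to $\hat g$ carry a hat.

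For a unit vector $v$, let $\gamma_v$ be its geodesic and put $N_v=v^\perp$. We identify $\ker\alpha_v$ with the space $N_v\oplus N_v$ of initial values $(J,J')$ of normal Jacobi fields. The Jacobi equation is
\[
 J''=\Rcal J,\qquad \Rcal J=-R(J,\dot\gamma)\dot\gamma,
\]
and $d\alpha$ restricts to the symplectic form
\[
 \omega\bigl((J_1,J_1'),(J_2,J_2')\bigr)=\ip{J_1'}{J_2}-\ip{J_1}{J_2'}.
\]

An Anosov metric has no conjugate points, and its flow is transitive with dense closed orbits. Its unstable and stable bundles are H\"older continuous and have the form
\[
 E^u=\{J'=U_+J\},\qquad E^s=\{J'=-U_-J\},
\]
where $U_\pm$ are symmetric and $W=U_++U_-$ is positive definite \cite{Klingenberg,Eberlein}. For the metric $g$, Riccati comparison gives
\begin{equation}\label{eq:pinch}
 I\le\Rcal\le3I,\qquad I\le U_\pm\le\sqrt3\,I.
\end{equation}

For $\zeta=(J,J')$ with stable and unstable parts $\zeta^s,\zeta^u$, set
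\begin{equation}\label{eq:Q}
 Q(\zeta)=\omega(\zeta^s,\zeta^u)=\ip{W^{-1}(J'+U_-J)}{J'-U_+J}.
\end{equation}
This quadratic form is invariant under the flow. We call a Lagrangian plane in $\ker\alpha$ \emph{positive} if $Q$ is positive definite on it. For every Anosov metric, the vertical plane $\{J=0\}$ is positive.

\begin{lemma}\label{lem:cone}
For the metric $g$, every positive Lagrangian plane has the form $\{(Be,e):e\in N_v\}$, where $B$ is symmetric and
\[
 -U_-^{-1}<B<U_+^{-1}.
\]
In particular, $\|B\|<1$.
\end{lemma}
\begin{proof}
Let $P$ be symmetric with $-U_-\le P\le U_+$, and put $S=P+U_-$. Then $0\le S\le W$, so $SW^{-1}S\le S$ and
\[
 Q(J,PJ)=\ip{W^{-1}SJ}{SJ}-\ip{SJ}{J}\le0.
\]
A positive plane therefore meets the graph of $P$ only at zero. The choice $P=0$ gives the stated form, and $B$ is symmetric because the plane is Lagrangian. The choices $P=\pm\tau U_\pm$ show that $I\mp\tau U_\pm B$ is invertible for $0\le\tau\le1$. Hence the real eigenvalues of $\pm U_\pm B$ are less than $1$, which is the required inequality. Finally, $U_\pm^{-1}\le I$ by \eqref{eq:pinch}.
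\end{proof}

\begin{lemma}\label{lem:algebra}
Let $B$ be a symmetric $2\times2$ matrix with $\|B\|<1$, and let $1\le\kappa\le3$. Then
\[
 \sqrt{\det(I-B^2)}\le1+(2-\kappa)\det B.
\]
If equality holds, the eigenvalues of $B$ have the same absolute value.
\end{lemma}
\begin{proof}
If $b_1,b_2$ are the eigenvalues, the right side is at least $1-|b_1b_2|$, and
\[
 (1-|b_1b_2|)^2-(1-b_1^2)(1-b_2^2)=(|b_1|-|b_2|)^2.\qedhere
\]
\end{proof}

The rest of this section applies to any Anosov metric on $M$. Fix $v\in SM$, and write $W^s,W^u$ for local strong stable and unstable leaves. For $s\in W^s(v)$ and $u\in W^u(v)$ near $v$, the \emph{temporal distance} $\Delta(s,u)$ is the unique small $t$ for which $\varphi_t(W^u(s))$ meets $W^s(u)$. It is preserved by time-preserving topological conjugacies.

Project the leaves along the flow to a small transversal through $v$. They become two transverse foliations, Lagrangian for $d\alpha$. Choose smooth Darboux coordinates $(p,q)\in\R^2\times\R^2$ in which $W^s(v)=\{q=0\}$ and $W^u(v)=\{p=0\}$. Thus $s$ and $u$ become vectors in $\R^2$. The stable leaf through $u$ is a graph $q=\sigma_u(p)$, and the unstable leaf through $s$ is a graph $p=\upsilon_s(q)$. Near the origin both have slope at most one.

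\begin{lemma}[Temporal distance estimates]\label{lem:temporal}
Up to an overall sign of $\Delta$, the following hold for small $s$ and $u$.
\begin{enumerate}
\item $|\Delta(s,u)|\le C\sup_p|\sigma_u(p)|$, where $p$ ranges over $|p|\le C(|s|+|u|)$.
\item $\Delta(s,u)=s\cdot u+O\bigl((|s|+|u|)^{2+\beta}\bigr)$ for some $\beta>0$.
\item If $E^s$ and $E^u$ are $C^1$, then $\Delta$ is $C^1$ and
\[
 \Delta(s,u)=s\cdot u+O\bigl(|s||u|(|s|+|u|)\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be the intersection point of the two graphs. Join $0,s,z,u,0$ by paths in the four leaves, each lying over a straight segment. The form $\alpha$ vanishes on strong leaves and equals one on the generator of the flow. By Stokes' theorem, $\pm\Delta(s,u)$ is the integral of $q\cdot dp$ around this quadrilateral. This gives (i).

By H\"older continuity, the slopes along the quadrilateral are $O((|s|+|u|)^\beta)$. This gives (ii).

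In case (iii) the foliations are $C^1$, and hence so is $\Delta$. The slope of the stable leaves vanishes on $\{q=0\}$, so it is $O(|q|)$. Gronwall's inequality gives $d\sigma_u=O(|u|)$, and likewise $d\upsilon_s=O(|s|)$. The side from $s$ to $z$ thus contributes $O(|s||u|^2)$. The side from $u$ to $z$ contributes $s\cdot u+O(|s||u|(|s|+|u|))$. The other two sides contribute nothing.
\end{proof}

\section{The conjugacy and its regularity}\label{sec:conj}

From now on, $g$ and $\hat g$ are as in Theorem~\ref{thm:main}.

\subsection{Definition and symmetry}
Every $\hat g$-geodesic in $X$ stays at bounded distance from a unique $g$-geodesic, and this correspondence is induced by an orbit equivalence of the two flows; see \cite{Gromov} and \cite[Appendix~B]{GKL}. Since the marked length spectra agree, Liv\v sic's theorem makes the orbit equivalence time-preserving. We obtain a homeomorphism
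\[
 \Phi:\hat SM\to SM,\qquad \Phi\circ\hat\varphi_t=\varphi_t\circ\Phi,
\]
with a lift that commutes with deck transformations and realizes this correspondence.

On the universal cover, $-\Phi(-w)=\varphi_{t(w)}\Phi(w)$ for a continuous function $t$. This function is invariant under the flow and under deck transformations, so it is a constant by transitivity. After replacing $\Phi$ by $\varphi_{t/2}\circ\Phi$, we have
\begin{equation}\label{eq:flip}
 \Phi(-w)=-\Phi(w).
\end{equation}

\subsection{Exponents of closed orbits}
We use two known results about an Anosov geodesic flow. Both concern the bounds
\begin{equation}\label{eq:growth}
 C^{-1}e^{\lambda_-t}|\zeta|\le|d\varphi_t\zeta|\le Ce^{\lambda_+t}|\zeta|,
 \qquad \zeta\in E^u,\quad t\ge0.
\end{equation}
\begin{itemize}
\item[(A)] If \eqref{eq:growth} holds with $0<\lambda_+<2\lambda_-$, then $E^s$ and $E^u$ are $C^1$ \cite{HP,Hasselblatt}.
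\item[(B)] If the positive Lyapunov exponents of all closed orbits lie in a compact subinterval of $(\lambda_-,\lambda_+)$, then \eqref{eq:growth} holds. This is Kalinin's theorem \cite[Theorem~1.3]{Kalinin}, applied to the H\"older cocycles $e^{-\lambda t}d\varphi_t|_{E^u}$, $\lambda\in\R$, over the subshift of a Markov section \cite{Bowen}.
\end{itemize}
By \eqref{eq:pinch}, the metric $g$ satisfies \eqref{eq:growth} with $\lambda_-=1$ and $\lambda_+=\sqrt3$. Its splitting is therefore $C^1$.

\begin{lemma}\label{lem:exponents}
The positive Lyapunov exponents $\lambda_1\le\lambda_2$ of every closed orbit of $\hat g$ lie in $[1,\sqrt3]$.
\end{lemma}
\begin{proof}
Let $w$ lie on the orbit, and let $T$ be its period. Use the coordinates of Lemma~\ref{lem:temporal} at $w$ and at $\Phi(w)$. Let $P$ be the return map at $w$; on the two axes it represents $\hat\varphi_T$. Fix a small $\eps>0$ and work in a neighborhood of $w$ that is small in terms of $\eps$. Constants below are independent of the integer $j$.

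\smallskip\noindent
\textit{Step 1: the lower bound.}
We choose $s_j$ and $u_j$ on the two axes so that $P^{-i}s_j$ and $P^iu_j$ stay in the neighborhood for $0\le i\le j$, and so that for large $j$,
\begin{equation}\label{eq:slow}
 |\hat\Delta(s_j,u_j)|\ge c\,e^{-2(\lambda_1+\eps)jT}.
\end{equation}
If $\lambda_1=\lambda_2$, take $s_j=u_j\in\R^2$ of length a small multiple of $e^{-(\lambda_1+\eps)jT}$. If $\lambda_1<\lambda_2$, take $s_j=P^js$ and $u_j=P^{-j}u$, where $s$ and $u$ lie off the fast invariant curves in the two axes. These vectors have length $e^{-\lambda_1jT+o(j)}$. Their directions tend to the two slow eigenlines, which pair nontrivially because $dP$ is symplectic. In both cases Lemma~\ref{lem:temporal}(ii) gives \eqref{eq:slow}.

The bounds \eqref{eq:growth} for $g$, and their time reversal, give $|\Phi s_j|+|\Phi u_j|\le Ce^{-jT}$. By Lemma~\ref{lem:temporal}(ii),
\[
 |\hat\Delta(s_j,u_j)|=|\Delta(\Phi s_j,\Phi u_j)|\le Ce^{-2jT}.
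\]
Since $\eps$ is arbitrary, $\lambda_1\ge1$.

\smallskip\noindent
\textit{Step 2: a decay estimate in the fast direction.}
Put $\rho_k=e^{-(\lambda_k-\eps)T}$. Choose $u\ne0$ on the unstable axis with $|P^{-i}u|\le C\rho_2^i$ for all $i\ge0$. Any small $u$ will do if $\lambda_1=\lambda_2$; otherwise take $u$ on the fast invariant curve.

Let $(p_0,q_0)$ lie on the local stable leaf through $P^{-j}u$, and put $(p_i,q_i)=P^i(p_0,q_0)$ for $0\le i\le j$. The first component of $P$ vanishes on $\{p=0\}$, so $|p_i|\le C\rho_1^i$. As $(p_j,q_j)$ lies on the stable leaf through $u$, we get $|q_j-u|\le C\rho_1^j$.

The second component $G$ of $P^{-1}$ vanishes on $\{q=0\}$. In an adapted norm it therefore satisfies
\[
 |G(p,q)-G(0,\tilde q)|\le\rho_1|q-\tilde q|+C|p||\tilde q|.
\]
Thus $\delta_i=|q_i-P^{i-j}u|$ obeys $\delta_{i-1}\le\rho_1\delta_i+C\rho_1^i\rho_2^{j-i}$. Summing gives
\[
 |q_0|\le C\sum_{i=0}^j\rho_1^{2i}\rho_2^{j-i}.
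\]
By Lemma~\ref{lem:temporal}(i), for all sufficiently small $s$,
\begin{equation}\label{eq:fast}
 |\hat\Delta(s,P^{-j}u)|\le C(j+1)\max(\rho_1^2,\rho_2)^j.
\end{equation}

\smallskip\noindent
\textit{Step 3: the upper bound.}
The vectors $\bar u_j=\Phi(P^{-j}u)$ tend to zero, and $|\bar u_j|\ge ce^{-\sqrt3jT}$ by \eqref{eq:growth} for $g$. Put $\bar s_j=\eta\bar u_j/|\bar u_j|$, with $\eta>0$ small and fixed. Lemma~\ref{lem:temporal}(iii) applies to $g$, and for large $j$ it gives
\[
 |\hat\Delta(\Phi^{-1}\bar s_j,P^{-j}u)|=|\Delta(\bar s_j,\bar u_j)|\ge\tfrac12\eta|\bar u_j|.
\]
Comparing with \eqref{eq:fast} and letting $\eps\to0$, we obtain $\min(2\lambda_1,\lambda_2)\le\sqrt3$. Since $2\lambda_1\ge2$, it follows that $\lambda_2\le\sqrt3$.
\end{proof}

\subsection{Differentiability}
\begin{proposition}\label{prop:C1}
The map $\Phi$ is a $C^1$ diffeomorphism. It carries $\hat\alpha$, $\hat\omega$ and $\hat Q$ to $\alpha$, $\omega$ and $Q$.
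\end{proposition}
\begin{proof}
By Lemma~\ref{lem:exponents}, (B) and (A), the splitting of $\hat g$ is also $C^1$. We now follow \cite{GRH}.

Fix $v=\Phi(w)$, and choose orthogonal vectors $s_1,s_2$ of the same small length on the stable axis at $v$. By Lemma~\ref{lem:temporal}(iii), the map
\[
 u\longmapsto\bigl(\Delta(s_1,u),\Delta(s_2,u)\bigr)
\]
is a $C^1$ chart of $W^u(v)$ near $v$. Its composition with $\Phi$ has the $C^1$ components $\hat\Delta(\Phi^{-1}s_i,\cdot)$. Hence $\Phi$ is $C^1$ on every unstable leaf, and similarly on every stable leaf.

For both flows the local product coordinates $(t,s,u)$ are $C^1$ charts, because the foliations are $C^1$. In these charts $\Phi$ is the product of the identity and its restrictions to one stable and one unstable leaf. So $\Phi$ is $C^1$, and the same argument applies to $\Phi^{-1}$.

The differential of $\Phi$ preserves the generators of the flows and the stable and unstable bundles. Since $\ker\alpha=E^s\oplus E^u$, we get $\Phi^*\alpha=\hat\alpha$. Stokes' theorem gives $\Phi^*d\alpha=d\hat\alpha$. The assertion about $Q$ follows from the first expression in \eqref{eq:Q}.
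\end{proof}

\section{Area estimates for symmetric fronts}\label{sec:front}

This section takes place in $(X,g)$. A \emph{symmetric sphere} is a $C^1$ embedded two-sphere $\Lambda\subset SX$ such that $-\Lambda=\Lambda$ and every tangent plane of $\Lambda$ is a positive Lagrangian plane in $\ker\alpha$. By \eqref{eq:flip} and Proposition~\ref{prop:C1}, each $\Phi(\hat S_yX)$ is a symmetric sphere. The projection $\pi(\Lambda)$ is its \emph{front}, which may be singular.

By Lemma~\ref{lem:cone}, $T_z\Lambda=\{(Be,e):e\in N_z\}$, with $B=B(z)$ continuous. Let $d\sigma$ be the area measure on $\Lambda$ for the metric in which $(Be,e)$ has length $|e|$. The \emph{signed area} of the front is
\[
 \Acal(\Lambda)=\int_\Lambda\det B\,d\sigma.
\]
Put $\kappa(z)=-K(N_z)\in[1,3]$.

\subsection{The Gauss--Bonnet identity}
\begin{lemma}\label{lem:GB}
Every symmetric sphere satisfies
\[
 \int_\Lambda(1-\kappa\det B)\,d\sigma=4\pi.
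\]
\end{lemma}
\begin{proof}
Orient $X$. Then $N\to SX$ is an oriented plane bundle, with the connection obtained by projecting the Levi-Civita connection. By the Gauss equation, its curvature form on $\ker\alpha$ is
\[
 \bigl((J_1,J_1'),(J_2,J_2')\bigr)\longmapsto\det(J_1',J_2')+K(N_z)\det(J_1,J_2).
\]
The map $(Be,e)\mapsto e$ identifies $T\Lambda$ with $N|_\Lambda$. With the resulting orientation, the curvature form restricts to $(1-\kappa\det B)\,d\sigma$. Its integral is $2\pi$ times the Euler number of $N|_\Lambda$, which is $\chi(\Lambda)=2$.
\end{proof}

\subsection{A body of constant width}
For $z\in\Lambda$ and $0\le\tau\le1$, let $Y_\tau$ be the Jacobi tensor along $\gamma_z$ with
\[
 Y_\tau(0)=\tau B,\qquad Y_\tau'(0)=I,
\]
written in a parallel frame.

\begin{lemma}\label{lem:width}
For sufficiently large $r$, the map $z\mapsto\gamma_z(r)$ embeds $\Lambda$ as the $C^2$ boundary $\Sigma$ of a compact convex body $D$, with outward unit normal $\dot\gamma_z(r)$. Moreover:
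\begin{enumerate}
\item $\det Y_0(r)>0$ and $\det Y_1(r)>0$;
\item the shape operator $\II=Y_1'(r)Y_1(r)^{-1}$ satisfies $\II>U_+$;
\item $D$ has diameter $2r$, and $\pi(\Lambda)\subset\operatorname{int}D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The planes $\{(\tau Be,e)\}$ form a compact family, and they are transverse to $E^s$ by Lemma~\ref{lem:cone}. Under the flow they approach $E^u$ uniformly. For large $r$, all the matrices $Y_\tau(r)$ are therefore invertible, and $\|\II-U_+\|<1$. Since there are no conjugate points, $\det Y_0(r)>0$. Continuity in $\tau$ proves (i).

Let $J$ be a unit eigenvector of $\II-U_+$, with eigenvalue $b$. The form $Q$ is flow invariant, so \eqref{eq:Q} gives
\[
 0<Q(J,\II J)=b+b^2\ip{W^{-1}J}{J}.
\]
As $|b|<1$ and $W\ge2I$, this forces $b>0$, proving (ii).

The map $z\mapsto\gamma_z(r)$ is a $C^1$ immersion with the $C^1$ unit normal $\dot\gamma_z(r)$. Its image is thus locally a $C^2$ surface. Fix $o\in X$. For large $r$, the convex function $t\mapsto d(o,\gamma_z(t))$ has positive derivative at $r$, for every $z$. Radial projection from $o$ then gives a local diffeomorphism $\Lambda\to S^2$, which must be a diffeomorphism. Hence $\Sigma$ is embedded and bounds a star-shaped body $D$. Its boundary is strictly convex by (ii), so shortest paths in $D$ are geodesics of $X$. Thus $D$ is convex.

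A geodesic meets $\Sigma$ in at most two points. For $\gamma_z$ these are $\gamma_z(r)$ and $\gamma_z(-r)=\gamma_{-z}(r)$, where we use $-\Lambda=\Lambda$. So every normal chord has length $2r$, and the front consists of the midpoints of these chords. A longest chord is normal to $\Sigma$, which proves (iii).
\end{proof}

\subsection{The sign of the area}
\begin{proposition}\label{prop:area}
Every symmetric sphere satisfies $\Acal(\Lambda)\le0$.
\end{proposition}
\begin{proof}
Fix $r$, $D$ and $\Sigma$ as in Lemma~\ref{lem:width}.

\smallskip\noindent
\textit{Step 1: Crofton's formula.}
Send a pair $(z,e)$, with $z\in\Lambda$ and $e\in S_{\pi z}X$, to the oriented geodesic $\gamma_e$. This is a $C^1$ map between four-manifolds. With respect to the Liouville measure on the space of geodesics, its Jacobian is $|\det B|\,|\ip ze|$. By Sard's theorem, almost every geodesic $\ell$ is a regular value. For such $\ell$, put
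\[
 n(\ell)=\sum_{z\in\Lambda,\ \pi z\in\ell}\sgn\det B(z).
\]
The area formula gives
\[
 \int n(\ell)\,d\ell=\int_\Lambda\det B\int_{S_{\pi z}X}|\ip ze|\,de\,d\sigma=2\pi\Acal(\Lambda).
\]
It suffices to prove $n(\ell)\le0$ for every regular value $\ell$ that meets the front.

Fix such an $\ell$, parametrized by arclength $s$. At each crossing of the front,
\begin{equation}\label{eq:generic}
 \det B(z)\ne0,\qquad \ip z{\dot\ell}\ne0.
\end{equation}
Since $\ell$ meets $\operatorname{int}D$, it crosses $\Sigma$ transversally at exactly two points $x_\pm$. It also crosses the outer parallel surface $\{d(\cdot,D)=r\}$ transversally at exactly two points, by convexity of $d(\cdot,D)$. For $x\in\Sigma$, define
\[
 h(x,s)=d(x,\ell(s)),\qquad f(x)=\min_sh(x,s),\qquad \Omega=\{x\in\Sigma:f(x)\le r\}.
\]

\smallskip\noindent
\textit{Step 2: the identity $n(\ell)=2\chi(\Omega)-2$.}
Suppose $h(x,s)=r$ and $x=\gamma_z(r)$. The derivative of $h$ along $\Sigma$ vanishes exactly when $\ell(s)=\gamma_z(0)$ or $\ell(s)=\gamma_z(2r)$. In either case $\partial_sh\ne0$, by \eqref{eq:generic} or by transversality. Thus $r$ is a regular value of both $h$ and $f$.

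The closed surface $Z=\{h=r\}$ bounds the compact three-manifold $\{h\le r\}$. Since $h$ is convex in $s$, this three-manifold deformation retracts onto the graph, over $\Omega$, of the nearest-point projection to $\ell$. Hence $\chi(Z)=2\chi(\Omega)$.

We compute $\chi(Z)$ again from the critical points of the function $s$ on $Z$. These are the points just listed. At each of them the Hessian of $s$ is $-(\partial_sh)^{-1}\Hess_\Sigma h$. As $Z$ is two-dimensional, its determinant has the sign of $\det\Hess_\Sigma h$.

At the two points with $\ell(s)=\gamma_z(2r)$, the form $\Hess_\Sigma h$ is the sum of $\II$ and the shape operator of a geodesic sphere. It is positive definite, so each of these points contributes $+1$.

At a point with $\ell(s)=\gamma_z(0)$, we have $\Hess_\Sigma h=Y_0'Y_0^{-1}-Y_1'Y_1^{-1}$, evaluated at $r$. The Wronskian is constant, so
\[
 Y_0^T(\Hess_\Sigma h)Y_1=(Y_0')^TY_1-Y_0^TY_1'=B.
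\]
By Lemma~\ref{lem:width}(i) and \eqref{eq:generic}, the critical point is nondegenerate and contributes $\sgn\det B$. The Poincar\'e--Hopf theorem now gives $\chi(Z)=n(\ell)+2$.

\smallskip\noindent
\textit{Step 3: $\Omega$ is not all of $\Sigma$.}
Let $\ell(s(z))$ be the point of $\ell$ nearest to $\gamma_z(r)$. The continuous function $s(z)-s(-z)$ is odd on the connected space $\Lambda$, so it vanishes at some $z$. If $\Omega=\Sigma$, the point $\ell(s(z))$ lies within distance $r$ of both $\gamma_z(r)$ and $\gamma_z(-r)$. It must then be their midpoint $\pi z$. Being a nearest point, it satisfies $\ip z{\dot\ell}=0$, contrary to \eqref{eq:generic}.

\smallskip\noindent
\textit{Step 4: the only local minima of $f$ are $x_+$ and $x_-$.}
Suppose $x=\gamma_z(r)$ is a local minimum with $f(x)=t>0$. The perpendicular from $x$ to $\ell$ is normal to $\Sigma$, so its foot is $\gamma_z(r+t)$ or $\gamma_z(r-t)$. In the first case, the convex function $d(\ell(s),D)$ has the positive critical value $t$. This is impossible because $\ell$ meets $D$.

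In the second case, let $J$ be the unstable Jacobi field along $\gamma_z$ with $J(r-t)=\dot\ell$. Vary the perpendicular with variation field $J$, moving its foot along $\ell$. The second variation formula gives
\[
 \Hess d(\cdot,\ell)\bigl(J(r),J(r)\bigr)\le\ip{U_+J}{J}\Big|_{r-t}^{r}<\ip{U_+J}{J}(r).
\]
Since $\Hess_\Sigma f=\Hess d(\cdot,\ell)-\II$ and $\II>U_+$, the Hessian of $f$ is negative on $J(r)$. This contradicts minimality.

\smallskip\noindent
\textit{Step 5: $\Omega$ is connected.}
Each component of $\Omega$ contains a local minimum of $f$, and hence contains $x_+$ or $x_-$. Suppose these two points lie in different components. Then they are separated on the sphere $\Sigma$ by a simple closed curve $c\subset\{f>r\}$.

The curve $c$ bounds a disc in $\Sigma$ that meets $\ell$ once, transversally. It therefore links the properly embedded line $\ell$. Fix $x\in c$. The geodesic cone from $x$ over $c$ is another disc bounded by $c$, so it meets $\ell$. Thus some segment $[x,x']$ with $x'\in c$ meets $\ell$, and
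\[
 d(x,x')\ge f(x)+f(x')>2r.
\]
This contradicts Lemma~\ref{lem:width}(iii).

\smallskip
By Steps 3 and 5, $\Omega$ is a connected compact surface with nonempty boundary. Hence $\chi(\Omega)\le1$, and Step 2 gives $n(\ell)\le0$.
\end{proof}

\begin{proposition}\label{prop:upper}
Every symmetric sphere satisfies
\[
 \int_\Lambda\sqrt{\det(I-B^2)}\,d\sigma\le4\pi.
\]
If equality holds, then $\Acal(\Lambda)=0$, and at every point the two eigenvalues of $B$ have the same absolute value.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:algebra} and \ref{lem:GB}, the integral is at most
\[
 \int_\Lambda\bigl(1+(2-\kappa)\det B\bigr)\,d\sigma=4\pi+2\Acal(\Lambda).
\]
Now apply Proposition~\ref{prop:area} and the equality case of Lemma~\ref{lem:algebra}.
\end{proof}

\section{The Riccati equation and the opposing estimate}\label{sec:riccati}

For $w\in\hat SM$, Lemma~\ref{lem:cone} lets us write the image of the vertical plane as
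\begin{equation}\label{eq:AB}
 d\Phi_w(0,\hat e)=(BA\hat e,A\hat e),\qquad \hat e\in\hat N_w,
\end{equation}
where $A:\hat N_w\to N_{\Phi w}$ is invertible. Both $A$ and $B$ are continuous in $w$. They are smooth along orbits, since $d\Phi$ intertwines the two linearized flows. A dot will denote the covariant derivative along an orbit.

\begin{lemma}\label{lem:riccati}
Along every orbit,
\begin{equation}\label{eq:riccati}
 \dot B=I-B\Rcal B-(AA^T)^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
Use parallel frames along a pair of corresponding geodesics. The map $d\Phi$ gives a fixed symplectic isomorphism between their spaces of normal Jacobi fields.

Fix a vector $\hat e$. Let $\hat J_t$ be the Jacobi field whose value and derivative at time $t$ are $(0,\hat e)$, and let $J_t$ be its image. At time $t$, the field $J_t$ has data $(Be,e)$, where $e=A(t)\hat e$. Differentiating with respect to the parameter $t$, we find that $\partial_t\hat J_t$ and $\partial_tJ_t$ have data
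\[
 (-\hat e,0)\qquad\text{and}\qquad(\dot Be+B\dot e-e,\ \dot e-\Rcal Be)
\]
at time $t$. Since $B$ is symmetric,
\[
 -|\hat e|^2=\hat\omega(\hat J_t,\partial_t\hat J_t)=\omega(J_t,\partial_tJ_t)=\ip{(\dot B-I+B\Rcal B)e}{e}.
\]
Substituting $\hat e=A^{-1}e$ and polarizing proves \eqref{eq:riccati}.
\end{proof}

Let $\hat\mu$ be the Liouville probability measure on $\hat SM$. Define the positive continuous function
\[
 \theta=|\det A|\sqrt{\det(I-B^2)}.
\]

\begin{proposition}\label{prop:lower}
We have $\int\theta^{-1}\,d\hat\mu\le1$. If $\theta\equiv1$, then $\dot B\equiv0$.
\end{proposition}
\begin{proof}
Put $G=(I-B^2)^{-1/2}$ and
\[
 H_1=G(AA^T)^{-1}G,\qquad H_2=GB(\Rcal-I)BG.
\]
The matrix $H_1$ is positive definite with determinant $\theta^{-2}$, and $H_2\ge0$ by \eqref{eq:pinch}. Equation \eqref{eq:riccati} becomes
\begin{equation}\label{eq:normalized}
 G\dot BG=I-H_1-H_2.
\end{equation}
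The trace of the left side is the derivative along the flow of the continuous function $\tr\operatorname{artanh}B$. Its integral vanishes because $\hat\mu$ is invariant. The arithmetic--geometric mean inequality therefore gives
\[
 2=\int(\tr H_1+\tr H_2)\,d\hat\mu\ge2\int\theta^{-1}\,d\hat\mu.
\]
If $\theta\equiv1$, equality holds, so $H_1=I$ and $H_2=0$ everywhere. Then $\dot B=0$ by \eqref{eq:normalized}.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $y\in X$, let $\Lambda_y=\Phi(\hat S_yX)$. By \eqref{eq:AB}, the measure $d\sigma$ on $\Lambda_y$ pulls back to $|\det A|\,dw$, where $dw$ is the round measure on $\hat S_yX$. Proposition~\ref{prop:upper} gives
\begin{equation}\label{eq:fibre}
 \frac1{4\pi}\int_{\hat S_yX}\theta\,dw\le1.
\end{equation}
The measure $\hat\mu$ is a constant multiple of $dw\,d\mathrm{vol}_{\hat g}(y)$, so $\int\theta\,d\hat\mu\le1$. Adding Proposition~\ref{prop:lower}, we obtain
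\[
 \int(\theta+\theta^{-1})\,d\hat\mu\le2.
\]
Hence $\theta\equiv1$.

By Proposition~\ref{prop:lower}, the continuous function $\det B$ is flow invariant, and so it is constant. Equality holds in \eqref{eq:fibre}, so Proposition~\ref{prop:upper} gives $\Acal(\Lambda_y)=0$. The constant $\det B$ is therefore zero. By the same proposition, the eigenvalues of $B$ have equal absolute value. Thus $B\equiv0$.

It follows from \eqref{eq:AB} that $\pi\circ\Phi$ is constant on each fibre. So $\pi\circ\Phi=F\circ\hat\pi$ for a $C^1$ map $F:M\to M$. Differentiating along the flow gives $dF(w)=\Phi(w)$ for every $\hat g$-unit vector $w$. Hence $F^*g=\hat g$, and $F$ is bijective because $\Phi$ is. Being an isometry, $F$ is smooth. It has a lift that commutes with deck transformations, so it is homotopic to the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:boundary}]
We use the standard gluing reduction; compare \cite{CD}. At a strictly convex boundary, the distances between nearby boundary points determine the full jet of the metric in boundary normal coordinates \cite{LSU}. After pulling back by a diffeomorphism isotopic to the identity relative to $\partial M_0$, we can therefore extend $\hat g$ by $g$ to a smooth negatively curved metric on $M$.

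Let $X_1\subset X$ be the preimage of $M\setminus\operatorname{int}M_0$. Take a geodesic segment of either metric with endpoints in $X_1$. Each of its chords through a lift of $M_0$ can be replaced by a chord of the other metric with the same endpoints and length. The two distance functions thus agree on $X_1\times X_1$.

The translation length of a deck transformation $\gamma$ is $L(\gamma)=\lim_kd(x,\gamma^kx)/k$, for any $x\in X_1$. So the marked length spectra agree. Theorem~\ref{thm:main} gives an isometry whose equivariant lift $F$ satisfies
\begin{equation}\label{eq:displacement}
 d(Fx,\gamma Fx)=d(x,\gamma x)\qquad\text{for all }x\in X_1\text{ and all }\gamma.
\end{equation}

Suppose $Fx\ne x$ for some $x\in X_1$. Since closed orbits are dense, there are deck transformations $\gamma_k$ whose axes converge to a geodesic through $x$ that misses $Fx$. Then $d(x,\gamma_kx)-L(\gamma_k)\to0$. Let $\rho_k$ be the distance from $Fx$ to the axis of $\gamma_k$. Comparison with curvature $-1$ gives
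\[
 \sinh\tfrac12d(Fx,\gamma_kFx)\ge\cosh\rho_k\,\sinh\tfrac12L(\gamma_k).
\]
Both $\rho_k$ and $L(\gamma_k)$ stay away from zero, so $d(Fx,\gamma_kFx)-L(\gamma_k)$ does too. This contradicts \eqref{eq:displacement}. Hence $F$ fixes $X_1$ pointwise, and it induces the required isometry of $M_0$.
\end{proof}

\section{AI disclosure}

The proofs in this paper were found and written by an AI system. They have not been refereed or formally verified.

\end{document}
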